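\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\mcon}{\xleftrightarrow{\,-\,}}

\title{The critical point of the loop $O(2)$ model\\ on the hexagonal lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that loop sizes in the loop $O(2)$ model on the hexagonal lattice have exponential tails for every edge weight $x<1/\sqrt2$. Macroscopic loops are known to exist for $1/\sqrt2\le x\le1$, so this confirms the critical point predicted by Nienhuis at $n=2$. It also locates the roughening transition of integer-valued Lipschitz functions on the triangular lattice. We couple the loops with a primal and a dual percolation configuration, which overlap when $x<1/\sqrt2$, and study how their clusters touch. If macroscopic loops existed, isolated touching points would occur both with probability bounded below and with probability tending to zero.
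\end{abstract}

\section{Introduction}

\subsection{Motivation and overview}

The loop $O(n)$ model is a random family of disjoint cycles on the hexagonal lattice, with weight $n$ for each cycle and weight $x$ for each edge. In 1982, Nienhuis \cite{Nie} predicted that for $0\le n\le2$ the loops are small when
\[
x<x_c(n):=\big(2+\sqrt{2-n}\,\big)^{-1/2},
\]
and macroscopic otherwise. At $n=1$ this is the critical point of the Ising model. At $n=0$ it is the inverse of the connective constant, computed by Duminil-Copin and Smirnov \cite{DS}. To our knowledge, the threshold has not been established for any other $n$. We refer to \cite{PS} for a survey.

At $n=2$ the loops are the level lines of a random Lipschitz function, and the transition is expected to be of Berezinskii--Kosterlitz--Thouless type. The range $x\ge x_c(2)=1/\sqrt2$ has seen much progress. Macroscopic loops were found at $x=1/\sqrt2$ by Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS}, at $x=1$ by Glazman and Manolescu \cite{GM1}, and on the whole interval $[1/\sqrt2,1]$ by Glazman and Lammers \cite{GL}. A recent preprint \cite{OAI} obtains convergence of the height function to the Gaussian free field (GFF) on that interval.

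Less is known below $1/\sqrt2$. Improving on Taggi \cite{Tag}, Glazman and Manolescu \cite{GM2} proved exponential decay for $x<1/\sqrt3+\delta$ with some small $\delta>0$. For the remaining values there is a dichotomy \cite{DGPS}: either loops decay exponentially, or they appear at every scale. Deciding between the two is difficult for several reasons. No monotonicity in $x$ is known, the model is not known to be integrable there, and a change of $x$ is expected to be only a marginal perturbation. The corresponding statement for the six-vertex model was obtained through the Bethe Ansatz or the random cluster model with $q>4$ \cite{DGHMT,RS,GP}, and neither tool is available here.

In this paper we prove exponential decay for all $x<1/\sqrt2$. The guiding idea comes from the work of Duminil-Copin, Lis and Qian on double random currents \cite{DLQ1,DLQ2}. They couple a primal and a dual percolation model with one height function, and identify the scaling limit from the Markov property of the clusters and the way in which these touch. We use a coupling of the same kind, and find that no consistent touching behaviour exists. Assuming that there are loops at every scale, we take three steps:
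\begin{itemize}
\item[(i)] We couple the loops with two percolation configurations and transfer crossing estimates to them. The two configurations overlap because $x<1/\sqrt2$.
\item[(ii)] By reversing a level line of the height function, we bound from below the expected number of pairs of boundary points joined by a cluster, in domains of arbitrary shape.
\item[(iii)] Using the overlap, we deduce that two large clusters touch at exactly one point with probability bounded below. We also deduce that one touching point forces a second one with probability close to one. This is a contradiction.
\end{itemize}

\paragraph{Notation}
Let $V$ be the triangular lattice. Its vertices, called \emph{sites}, are the faces of the hexagonal lattice. Let $T$ be the set of upward-pointing faces of $V$, which we simply call \emph{triangles}. Every edge of $V$ belongs to exactly one triangle. We identify a triangle with its centre, and join two triangles when they share a site. This makes $T$ another triangular lattice. We write $\Lambda_r(y)$ for the closed hexagonal ball of $T$ with radius $r$ and centre $y$, and $\Ann(y,r):=\Lambda_{2r}(y)\setminus\Lambda_r(y)$. Constants $c,c_1,c_2,\dots$ are positive and depend only on $x$.

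\subsection{Exponential decay in the loop $O(2)$ model}

A \emph{loop configuration} is a subgraph of the hexagonal lattice in which all degrees are $0$ or $2$. Given a finite set $A$ of edges and a loop configuration $\xi$, let $\mathbf P^\xi_{A,x}$ be the probability measure on loop configurations $\omega$ that agree with $\xi$ off $A$, with
\[
\mathbf P^\xi_{A,x}(\omega)\propto x^{|\omega\cap A|}\,2^{\#\{\text{loops of $\omega$ meeting $A$}\}}.
\]
For $x\le1/\sqrt2$ there is a unique translation-invariant Gibbs measure $\mathbf P_x$, see Theorem~\ref{thm:DGPS}. Let $\mathsf R$ be the supremum of the diameters of the loops surrounding the site $0$.

\begin{theorem}[Exponential decay below $1/\sqrt2$]\label{thm:main}
For every $0<x<1/\sqrt2$, there exists $c>0$ such that
\[
\mathbf P_x[\mathsf R\ge k]\le e^{-ck}\qquad\text{for all }k\ge1.
\]
\end{theorem}

Together with \cite{DGPS,GL}, this shows that for $x\in(0,1]$, macroscopic loops exist if and only if $x\ge1/\sqrt2$.

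\begin{remark}
The following heuristic, in the language of \cite{DLQ1}, motivates the proof and is not used in it. Suppose that the height function converged to a multiple of the GFF, and let $2\lambda$ be the height gap across a level line. The loops carry independent signs, which forces one unit of height to equal $2\lambda$ \cite{ASW,AS}. The second family of interfaces in our coupling has heights half a unit above and below it, so it would be described by a two-valued set whose two values are one unit apart. The overlap makes these interfaces branch, and this requires the two values to be more than $2\lambda$ apart. Steps (ii) and (iii) express this conflict on the lattice, without taking a scaling limit.
\end{remark}

\subsection{Localisation of Lipschitz functions}

Let $U\ni0$ be a finite set of sites such that $U$ and $V\setminus U$ are connected. Sample $h:V\to\mathbb Z$, equal to zero off $U$ and with $|h_u-h_v|\le1$ for neighbours $u,v$, with probability proportional to $x^{\#\{uv:\,h_u\ne h_v\}}$. The level lines of $h$ form a loop $O(2)$ model with empty boundary conditions. Given the loops, $h$ is their nesting field: it changes by an independent uniform sign across each loop.

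\begin{corollary}[Localisation]\label{cor:lip}
For every $0<x<1/\sqrt2$, the variable $h_0$ has exponential tails uniformly in $U$. In particular, $\sup_U\operatorname{Var}(h_0)<\infty$.
\end{corollary}

In contrast, the variance diverges logarithmically for $x\in[1/\sqrt2,1]$ by \cite{GL}.

\paragraph{Organization}
Section~\ref{sec:input} states the results that we borrow. Sections~\ref{sec:prelim}, \ref{sec:pairs} and~\ref{sec:touch} carry out steps (i), (ii) and (iii) respectively. Corollary~\ref{cor:lip} is proved at the end of Section~\ref{sec:touch}.

\section{Input from earlier work}\label{sec:input}

We need one result specific to the model. Let $A_k$ be the annulus of the hexagonal lattice formed by the edges of the hexagons at distance between $k$ and $2k$ from $0$.

\begin{theorem}[Dichotomy; {\cite[Theorem 1]{DGPS}} with $n=2$]\label{thm:DGPS}
Let $x\le1/\sqrt2$. There is a unique translation-invariant Gibbs measure $\mathbf P_x$. It has no infinite path, and it is the infinite-volume limit under empty boundary conditions. Exactly one of the following holds.
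\begin{itemize}
\item[\textup{(A1)}] There is $c>0$ such that $\mathbf P_x[\mathsf R\ge k]\le e^{-ck}$ for all $k\ge1$.
\item[\textup{(A2)}] There is $c>0$ such that for all $k>1$ and all $\xi$,
\[
c\le\mathbf P^\xi_{A_k,x}[\text{some loop in $A_k$ surrounds }0]\le1-c.
\]
\end{itemize}
\end{theorem}

\paragraph{Monotonicity}
Consider a strictly positive probability measure $\mu$ on a finite product of finite totally ordered sets. Suppose that it satisfies the \emph{lattice condition} $\mu(a\vee a')\mu(a\wedge a')\ge\mu(a)\mu(a')$. Then, after fixing any set of coordinates, $\mu$ satisfies the FKG inequality, and the conditional law is stochastically increasing in the fixed values. For two-valued spins, it suffices to check the condition when $a$ and $a'$ differ at two coordinates. See \cite{Hol} and \cite[Chapter 2]{Gri}.

\paragraph{Planarity}
We also use the elementary facts on site percolation in a triangulated topological rectangle \cite{Kes}. Either an open path joins one pair of opposite arcs, or a closed path joins the other pair. Among the closed crossings, if any, there is one nearest to a given arc of the first pair. It is determined by the vertices on it and between it and that arc. Each of its vertices is joined to that arc by a path whose intermediate vertices are open.

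\section{Preliminaries on discrete models}\label{sec:prelim}

From now on we fix $x<1/\sqrt2$ and set
\[
\ep:=x^{-2}-2>0 .
\]

\subsection{Domains and quads}

A \emph{domain} $D$ is the closed region bounded by a simple cycle $\partial D$ of $T$. Let $T(D)$ be the set of triangles in its interior and $V(D)$ the set of sites in $D$. A site of $V(D)$ is a \emph{boundary site} if it belongs to a triangle of $\partial D$.

Let $G(D)$ be the graph on $V(D)$ formed by the edges of $V$ that are contained in $D$. It is connected, and its bounded faces are faces of $V$. An edge of $G(D)$ either belongs to a triangle of $T(D)$ or joins two boundary sites. The closed walk around the unbounded face, called the \emph{outer walk}, lists the boundary sites in the order in which their triangles appear along $\partial D$.

A \emph{quad} is a domain $Q$ whose boundary triangles are partitioned into four consecutive non-empty arcs $E,I,E',I'$. We call $E,E'$ the \emph{ends} and $I,I'$ the \emph{sides}. A \emph{path in $Q$} is a path of $T$ contained in $Q$ whose intermediate triangles belong to $T(Q)$. The outer walk of $G(Q)$ splits accordingly. Its ends are the two subwalks through the sites of $E$ and $E'$, and its sides are the two complementary subwalks, with their endpoints included.

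For an integer $M\ge3$, we say that $Q$ is \emph{$M$-long} if, for some $y\in T$ and some integer $r\ge1$, one end lies in $\Lambda_r(y)$ and the other avoids the interior of $\Lambda_{Mr}(y)$. No regularity of the sides is assumed.

\begin{lemma}[Cutting a quad]\label{lem:cut}
An $M^m$-long quad can be cut into $m$ consecutive $M$-long quads, with disjoint interiors, whose sides are disjoint subarcs of $I$ and $I'$.
\end{lemma}

\begin{proof}
For $m\ge2$, the arcs of $\partial\Lambda_{Mr}(y)$ inside $Q$ separate $E$ from $E'$. Since $Q$ is a disc, one of them does so alone. This arc joins $I$ to $I'$ and splits $Q$ into an $M$-long quad and an $M^{m-1}$-long quad. Iterate.
\end{proof}

\subsection{A coupling of two percolation configurations with the loops}

Colouring the loops with two colours leads to two spin configurations, as in \cite{CPS,GM1}. Glazman and Lammers \cite{GL} added a pair of percolation configurations on $T$ to this picture, and these are dual to each other at $x=1/\sqrt2$. We use the version in which they overlap. It plays the role of the master coupling of \cite{DLQ1}; see also \cite{Lis}.

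For a domain $D$, consider triples $(b,w,s)$ with $b,w\in\{-,+\}^{V(D)}$ and $s\in\{-,0,+\}^{T(D)}$ such that
\begin{itemize}
\item $b=+$ on the boundary sites;
\item $b$ is constant on each triangle $t$ with $s_t\ge0$;
\item $w$ is constant on each triangle $t$ with $s_t\le0$.
\end{itemize}
Give such a triple a probability proportional to $\ep^{\#\{t:\,s_t=0\}}$, and put $\sigma:=bw$. Let $\mu_D$ be the law of $s$ and $\nu_D$ the law of $\sigma$.

The primal and dual configurations are $\omega^+:=\{s\ge0\}$ and $\omega^-:=\{s\le0\}$. Each of them partitions $V(D)$ into clusters, a triangle connecting its three sites. Let $k^+(s)$ be the number of clusters of $\omega^+$ without boundary sites, and $k^-(s)$ the number of all clusters of $\omega^-$. Let $k(\sigma)$ be the number of monochromatic clusters of $\sigma$ in $G(D)$ without boundary sites. Let $d(\sigma)$ be the number of edges in triangles of $T(D)$ whose endpoints have different values of $\sigma$.

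\begin{proposition}[Coupling]\label{prop:coupling}
The following properties hold.
\begin{enumerate}
\item We have $\mu_D(s)\propto\ep^{\#\{t:\,s_t=0\}}2^{k^+(s)+k^-(s)}$. Given $s$, the values of $b$ and $w$ on the clusters counted by $k^+$ and $k^-$ respectively are independent uniform signs.
\item We have $\nu_D(\sigma)\propto2^{k(\sigma)}x^{d(\sigma)}$. Given $\sigma$, the spin $b$ is constant on each cluster of $\sigma$, and its values on the clusters counted by $k$ are independent uniform signs.
\item Both $\mu_D$ and $\nu_D$ satisfy the lattice condition.
\item Let $D'\subset D$ be a domain, and set $s=+$ on $\partial D$. Given $s$ off $T(D')$, the law of $s$ on $T(D')$ is $\mu_{D'}$ if $s=+$ on $\partial D'$, and is the image of $\mu_{D'}$ under $s\mapsto-s$ if $s=-$ on $\partial D'$.
\item For every $t\in T(D)$, we have $\mu_D[s_t=0\mid s_u,\,u\ne t]\ge\kappa:=\ep/(\ep+8)$.
\end{enumerate}
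\end{proposition}

\begin{proof}
Property 1 follows by summing over $b$ and $w$. Summing over $s$ instead, a triangle receives the weight
\begin{equation}\label{eq:weights}
2+\ep=x^{-2},\qquad1,\qquad\text{or}\qquad0,
\end{equation}
according to whether both, exactly one, or neither of $b,w$ is constant on it. The weight is non-zero exactly when $b$ agrees on those sites of the triangle where $\sigma$ agrees. It then equals $x^{-2}$ if $\sigma$ is constant on the triangle and $1$ otherwise. This gives Property~2.

The number of clusters is a supermodular function of the set of open triangles. Taking maxima and minima of $s$ amounts to taking unions and intersections of $\omega^+$, and intersections and unions of $\omega^-$. Hence $\mu_D$ satisfies the lattice condition.

For $\nu_D$ we repeat the computation of \cite{DGPS}. Keep only the edges in triangles of $T(D)$, and join all boundary sites to a ghost vertex that counts as having both signs. Up to a constant, $k=k_++k_-$, where $k_\pm$ counts the clusters of sign $\pm$. Fix $\sigma$ off two sites $u,v$, and for a function $f$ of $(\sigma_u,\sigma_v)$ put
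\[
\delta f:=f(++)+f(--)-f(+-)-f(-+).
\]
If $uv$ is not an edge, then $\delta d=0$, and $\delta k_\pm\ge0$ by supermodularity. If $uv$ is an edge, then $\delta d=-2$, and this edge lowers each of $\delta k_\pm$ by at most one. It has no effect on $\delta k_+$ if the third site of its triangle is $+$, and none on $\delta k_-$ if that site is $-$. Thus $2^{\delta k}x^{\delta d}\ge x^{-2}/2\ge1$, which proves Property~3.

A cycle of $+$ triangles wires the sites next to it in $\omega^+$ and disconnects its interior from its exterior in $\omega^-$. The reverse holds for a cycle of $-$ triangles. This gives Property~4. Finally, changing $s_t$ from $\pm$ to $0$ multiplies the weight by at least $\ep/4$, which gives Property~5.
\end{proof}

An \emph{interface} of $\sigma$ is a maximal dual path or a dual cycle of $G(D)$ that crosses only edges with different values of $\sigma$. By Property~2, if $\sigma$ is conditioned to be constant outside a simply connected set of non-boundary sites, then its interfaces form the loop $O(2)$ model there, with empty boundary conditions.

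The pair $(b,w)$ records the height function modulo $4$, through the cyclic order $(+,+)$, $(+,-)$, $(-,-)$, $(-,+)$. The boundary condition $b=+$ then says that the boundary heights lie in $\{0,1\}$.

\subsection{Crossing estimates}

From here until the end of Section~\ref{sec:isolated}, we assume that \textup{(A2)} holds. Our goal is to reach a contradiction.

\begin{lemma}[Circuits]\label{lem:rsw}
There exist $c,r_0>0$ such that the following holds for $r\ge r_0$ and $D\supset\Lambda_{4r}(y)$, for both $\mu_D$ and $\nu_D$. Condition on arbitrary values outside $\Ann(y,r)$, and on the value $+$ on an arbitrary subset of $\Ann(y,r)$. Then with probability at least $c$, the annulus contains a circuit of pluses surrounding $\Lambda_r(y)$.
\end{lemma}

\begin{proof}
By monotonicity we may ignore the conditioning inside the annulus. We start with $\nu_D$. Take a ball of radius $4k$ in the annulus, and condition $\sigma$ to be $-$ outside this ball. By (A2), with probability at least $c$ a loop lies in the concentric copy of $A_k$ and surrounds the centre. One of its two sides carries a circuit of pluses, which surrounds the concentric ball of radius $k/2$. By monotonicity, such a circuit has probability at least $c$ under every conditioning outside the ball.

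Take $k=\lfloor r/100\rfloor$ and place a bounded number of such balls around the annulus, so that consecutive balls of radius $k/2$ overlap. Two circuits with overlapping interiors either meet or are nested. Hence, if every ball contains its circuit, the union of these circuits contains one around $\Lambda_r(y)$. The FKG inequality gives the claim for $\nu_D$. By symmetry it also holds with the signs exchanged.

Now consider the coupling in $\Lambda_{20k}(y)$. With probability at least $c^2$, the spin $\sigma$ has a circuit of minuses in $\Ann(y,k)$ and a circuit of pluses in $\Ann(y,4k)$. The cluster of the first circuit then has no boundary site. By Property~2, with conditional probability $1/2$ the spin $b$ changes across the outer interface of this cluster. In that case all triangles along the interface have $s=-$, and they form a circuit of $T$ around $\Lambda_{k/2}(y)$.

By Property~4 and monotonicity, any ball of radius $20k$ inside $D$ therefore contains a circuit of $+$ triangles around the concentric ball of radius $k/2$, with probability at least $c^2/2$, whatever the values of $s$ outside it. We conclude by the same gluing, with $k=\lfloor r/500\rfloor$.
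\end{proof}

By Property~4, the measure $\mu_Q$ is $\mu_D$, for a large $D$, conditioned on $s=+$ off $T(Q)$. Applying the lemma in dyadic annuli gives
\begin{equation}\label{eq:crosscut}
\inf_{Q\ M\text{-long}}\mu_Q[\text{a path in $Q$ through $+$ triangles joins $I$ to $I'$}]\xrightarrow[M\to\infty]{}1.
\end{equation}
Gluing circuits along a segment shows that for a lattice parallelogram $R$ of fixed aspect ratio,
\begin{equation}\label{eq:box}
\mu_R[\text{a path in $R$ through $+$ triangles joins the two short arcs}]\ge c,
\end{equation}
uniformly in the size of $R$ once it is large. Here $c$ depends also on the aspect ratio.

\section{A lower bound on boundary connections}\label{sec:pairs}

For $e,e'\in\partial Q$, write $e\mcon e'$ if there is a path in $Q$ from $e$ to $e'$ whose intermediate triangles all have $s=-$. The boundary condition of $\mu_Q$ is the least favourable one for this event. The purpose of this section is to prove the following estimate.

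\begin{proposition}[Connected pairs]\label{prop:pairs}
There exist $M_0$ and $c_1>0$ such that for every $M_0$-long quad $Q$,
\[
\sum_{e\in I}\sum_{e'\in I'}\mu_Q[e\mcon e']\ge c_1 .
\]
\end{proposition}

\subsection{Reversing a level line}

To each step $a$ of the outer walk of $G(Q)$ we assign a triangle $e(a)\in\partial Q$. It is the triangle whose sites are being listed when the step is taken or, if the step passes from one triangle to the next, the first of these two. Each triangle is assigned to at most three steps.

\begin{lemma}[Switching]\label{lem:switch}
Let $a,a'$ be steps of the outer walk with $e:=e(a)\in I$ and $e':=e(a')\in I'$. Then
\[
\nu_Q[\text{an interface of $\sigma$ runs from $a$ to $a'$}]\le\mu_Q[e\mcon e'].
\]
\end{lemma}

\begin{proof}
The steps $a,a'$ cut the outer walk into two parts $S_1,S_2$. The triangles $e,e'$ cut $\partial Q$ into two open arcs, whose boundary sites lie in $S_1$ and $S_2$ respectively. We give pairs $(b,w)$ the product of the weights \eqref{eq:weights}, and let $Z$ be the total weight of those with $b=+$ on the boundary sites.

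Take such a pair, of non-zero weight, with an interface $\alpha$ from $a$ to $a'$. The clusters of $\sigma$ on both sides of $\alpha$ contain boundary sites. Hence $b=+$ on both sides of $\alpha$, and $w$ changes across it. Now flip both $b$ and $w$ at all sites on the $S_2$ side of $\alpha$. For the height function, this reverses the orientation of the level line $\alpha$.

On a triangle of $T(Q)$ crossed by $\alpha$, the spin $b$ was constant and $w$ was not. After the flip $w$ is constant and $b$ is not, so the weight is still $1$. The weights of the other triangles do not change. In the new pair, $\alpha$ is the interface of $b$ that starts at $a$, so the map is injective. The left-hand side is therefore at most $Z'/Z$, where $Z'$ is the total weight of the pairs with $b=+$ on $S_1$ and $b=-$ on $S_2$.

Expand $Z'$ as a sum over $s$. A given $s$ contributes either zero or $\ep^{\#\{t:\,s_t=0\}}2^{k^+(s)+k^-(s)}$, which is its contribution to $Z$. It contributes zero if a path in $Q$ through triangles with $s\ge0$ joins the two open arcs, since $b$ is constant along such a path. If there is no such path, then $e\mcon e'$ by planar duality. Thus $Z'/Z\le\mu_Q[e\mcon e']$.
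\end{proof}

\subsection{Interfaces across a long quad}

It remains to show that an interface of $\sigma$ joins the two sides with probability bounded below. This does not follow directly from Lemma~\ref{lem:rsw}, because the interface has to reach a boundary of arbitrary shape.

Let $W$ be one of the pieces obtained by cutting $Q$ as in Lemma~\ref{lem:cut}. A monochromatic cluster of $\sigma$ in $G(W)$ is \emph{spanning} if it meets both ends of the outer walk. We call $W$ \emph{bad} if some spanning cluster meets neither side.

\begin{lemma}\label{lem:bad}
As $M\to\infty$, the probability $\nu_Q[W\text{ is bad}]$ tends to $0$, uniformly in $Q$ and in the $M$-long piece $W$.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider a spanning cluster of minuses. If it meets neither side, there is a path of pluses from end to end on each side of it. Among the paths of pluses that meet the ends only at their extremities, reveal the one nearest to $I$ and the one nearest to $I'$. We may assume that they are disjoint. Let $U$ be the set of sites strictly between them and not on the outer walk of $G(W)$. These sites are unexplored. We have to bound the probability of the decreasing event $\mathcal A$ that a path of minuses through $U$ joins the two ends.

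Every neighbour of $U$ lies in one of four connected sets: the two ends, and the two revealed paths without their extremities. By monotonicity, we may condition on $\sigma=+$ on the last two sets and on $\sigma=-$ at all other sites off $U$.

Compare the resulting law on $U$ with $\nu_D$, for a large $D$, conditioned on $\sigma=-$ on the two ends and $\sigma=+$ at all other sites off $U$. The neighbours of $U$ carry the same spins in both cases. In both cases $k(\sigma)$ is the number of clusters contained in $U$, plus a term that varies by at most $4$. So the density of the first law with respect to the second is at most $2^8$.

Under the second law, no site in the annular region between the two ends is conditioned to be $-$. This region contains $\log_2M-O(1)$ disjoint annuli to which Lemma~\ref{lem:rsw} applies, and a circuit of pluses in any of them rules out $\mathcal A$.
\end{proof}

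\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Let $\eta:=1/56$. Choose $M$ so that the probability in Lemma~\ref{lem:bad} is at most $\eta$ and the one in \eqref{eq:crosscut} is at least $1-\eta$. Put $M_0:=M^9$, and cut $Q$ into nine $M$-long quads
\[
B_0,\ W_1,\ B_1,\ W_2,\ B_2,\ W_3,\ B_3,\ W_4,\ B_4 .
\]
Let $\mathcal G$ be the event that in each of $B_1,B_2,B_3$, a path through $+$ triangles joins the two sides. Under $\mu_Q$, the annuli between the ends of each $B_j$ contain no triangle conditioned on a value other than $+$. The argument giving \eqref{eq:crosscut} therefore yields $\mu_Q[\mathcal G]\ge1-3\eta$.

Condition on $s\in\mathcal G$. No cluster of $\omega^-$ crosses one of the three paths, and a cluster of $\omega^+$ that does so contains a boundary site. By Property~1, the restrictions of $\sigma$ to the four regions delimited by the paths are independent, and each is symmetric under a change of sign. Let $\beta_i$ be the conditional probability that $W_i$ is bad.

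By planarity, at most one spanning cluster of $W_i$ meets the side $I$. Let $\tau_i$ be its sign, with $\tau_i:=0$ if there is none. The variables $\tau_i$ are conditionally independent and symmetric.

Suppose that no monochromatic path joins the two sides of $W:=W_1\cup B_1\cup W_2$. Then $W$ has spanning clusters of both signs, neither of which meets both sides. By planarity, one of them avoids $I'$. It contains a spanning cluster of $W_1$ and one of $W_2$. If neither piece is bad, both of these meet $I$, and so $\tau_1=\tau_2\ne0$. This has conditional probability at most $1/2$.

By symmetry, a path of pluses therefore joins the sides of $W$ with conditional probability at least $\frac12(\frac12-\beta_1-\beta_2)_+$. Independently, a path of minuses joins the sides of $W_3\cup B_3\cup W_4$ with conditional probability at least $\frac12(\frac12-\beta_3-\beta_4)_+$. Averaging over $s$, both paths exist with probability at least
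\[
\tfrac14\big(\tfrac14-3\eta-4\eta\big)=\tfrac1{32}.
\]
In that case an interface between them runs from a step $a$ to a step $a'$ on opposite sides. Thanks to the spare pieces $B_0$ and $B_4$, we have $e(a)\in I$ and $e(a')\in I'$. Summing Lemma~\ref{lem:switch} over $a$ and $a'$ proves the claim with $c_1=1/288$.
\end{proof}

\section{Touching points (proof of Theorem~\ref{thm:main})}\label{sec:touch}

So far we have used nothing that fails at $x=1/\sqrt2$. The overlap $\{s=0\}$ enters now, through Property~5.

\subsection{From expected numbers to probabilities}

Proposition~\ref{prop:pairs} bounds an expectation, which could be carried by a very unlikely event. We convert it into a probability by opening the triangles of the overlap gradually.

Let $s$ have law $\mu_D$, and let $(u_t)_{t\in T(D)}$ be independent uniform labels in $[0,1]$. For $p\in[0,1]$, call $t$ \emph{$p$-open} if $s_t=-$, or if $s_t=0$ and $u_t\le p$. Otherwise call it \emph{$p$-closed}. Let $\omega_p$ be the set of $p$-open triangles, so that $\omega_1=\omega^-$. Note that the law of $s$ does not depend on $p$.

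For an increasing function $f$, set $\Delta_tf(\omega):=f(\omega\cup\{t\})-f(\omega\setminus\{t\})$. As in Russo's formula, the derivative of $\Eb f(\omega_p)$ equals $\sum_t\Eb[\rho_t\,\Delta_tf(\omega_p)]$. Here $\rho_t$ is the conditional density of $\{s_t=0,u_t=p\}$ given the variables at all other triangles. By Property~5 we have $\rho_t\ge\kappa$, and so
\begin{equation}\label{eq:russo}
\frac{d}{dp}\Eb f(\omega_p)\ge\kappa\sum_t\Eb\,\Delta_tf(\omega_p).
\end{equation}
This remains true if we fix the variables at some triangles and omit those from the sum. For $p>1/2$, it also remains true if we condition some triangles to be $\frac12$-closed, since this only increases their $\rho_t$.

For a quad $Q\subset D$, let $N_p(Q)$ be the number of $e\in I$ that are joined to $I'$ by a path in $Q$ with $p$-open intermediate triangles.

\begin{lemma}[Expected number of contacts]\label{lem:contacts}
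There exists $c_2>0$ such that for every $M_0$-long quad $Q\subset D$, conditionally on any values of the variables off $T(Q)$, we have $\Eb N_{1/2}(Q)\ge c_2$.
\end{lemma}

\begin{proof}
We may assume that $\Eb N_{1/2}\le1/2$. Then $\Pb[N_p=0]\ge1/2$ for all $p\le1/2$.

On $\{N_p=0\}$, a path in $Q$ through $p$-closed triangles joins the two ends. Take the one nearest to $I'$, and let $J$ be the set of its intermediate triangles. The region between $I$ and $J$ is an $M_0$-long quad $Q_J$ whose interior is unexplored. By monotonicity and Property~4, the conditional law of $s$ on $T(Q_J)$ is stochastically smaller than $\mu_{Q_J}$. By Proposition~\ref{prop:pairs}, the conditional expectation of the number of pairs $(e,t)\in I\times J$ with $e\mcon t$ in $Q_J$ is at least $c_1$.

Each $t\in J$ is joined to $I'$ through $p$-open triangles. Hence $\Delta_tN_p$ is at least the number of $e$ paired with $t$. By \eqref{eq:russo}, the derivative of $\Eb N_p$ is at least $\kappa c_1/2$ on $(0,1/2)$. We may take $c_2:=\kappa c_1/4$.
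\end{proof}

\begin{lemma}[Touching a closed boundary]\label{lem:touch}
There exists $c_3>0$ with the following property. Let $Q\subset D$ be an $M_0$-long quad with $I\subset T(D)$. Condition on any values of the variables off $I\cup T(Q)$, and on all triangles of $I$ being $\frac12$-closed. Then with probability at least $c_3$, some $1$-open triangle of $I$ is joined to $I'$ by a path in $Q$ through $1$-open triangles.
\end{lemma}

\begin{proof}
Let $\mathcal E_p$ be the event in the statement, with $p$-open in place of $1$-open, and let $p\in(1/2,1)$. If $\mathcal E_p$ fails, the two ends are joined by a path through $p$-closed triangles of $I\cup T(Q)$. Take the one nearest to $I$, and let $J$ be the set of its intermediate triangles. Each $t\in J$ either lies in $I$ or is joined, through $p$-open triangles, to a $p$-open triangle of $I$.

The region between $J$ and $I'$ is an $M_0$-long quad with unexplored interior. By Lemma~\ref{lem:contacts} and $p\ge1/2$, the conditional expectation of the number of $t\in J$ joined to $I'$ through $p$-open triangles is at least $c_2$. Opening any such $t$ makes $\mathcal E_p$ occur. Thus \eqref{eq:russo} gives
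\[
\frac{d}{dp}\Pb[\mathcal E_p]\ge\kappa c_2\,\big(1-\Pb[\mathcal E_p]\big),
\]
and we may take $c_3:=1-e^{-\kappa c_2/2}$.
\end{proof}

\subsection{Isolated touching points}\label{sec:isolated}

Let $R$ be a lattice parallelogram of $T$ with height $n$ and horizontal length $2M_0n$. We regard it as an $M_0$-long quad whose sides are the top and the bottom, and we work with $D=R$.

If the two ends are joined by a path in $R$ through $\frac12$-closed triangles, let $\Gamma$ be the highest such path. An intermediate triangle of $\Gamma$ is a \emph{touching point} if it is $1$-open and is joined to the bottom through $1$-open triangles strictly below $\Gamma$. Set
\[
\mathcal Y_n:=\{\Gamma\text{ exists and has exactly one touching point}\}.
\]

\begin{lemma}\label{lem:lower}
We have $\liminf_{n\to\infty}\Pb[\mathcal Y_n]>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:box}, with probability at least $c$ the ends are joined by a path through $+$ triangles. Let $\gamma$ be the lowest one. Let $\mathcal A_e$ be the event that $e$ is an intermediate triangle of $\gamma$ and is joined to the top through $\frac12$-open triangles above $\gamma$. The region above $\gamma$ is an $M_0$-long quad with unexplored interior, so Lemma~\ref{lem:contacts} gives
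\[
\sum_e\Pb[\mathcal A_e]\ge c\,c_2 .
\]

Take a configuration in $\mathcal A_e$, and change the variables at $e$ so that $s_e=0$ and $u_e>1/2$. The path $\gamma$ is still $\frac12$-closed, so $\Gamma$ exists and lies weakly above $\gamma$. It has to meet the path from $e$ to the top, and can only do so at $e$. Hence $e\in\Gamma$.

Since $\gamma$ was the lowest crossing, $e$ is joined to the bottom through $1$-open triangles below $\gamma$. So $e$ is a touching point. A path from the bottom to $\Gamma$ has to meet $\gamma$, and $e$ is the only $1$-open triangle there. So there is no other touching point.

By Property~5, it follows that
\[
\Pb[\mathcal Y_n,\text{ the touching point is }e]\ge\tfrac\kappa2\,\Pb[\mathcal A_e].
\]
The events on the left are disjoint. Summing over $e$ gives $\Pb[\mathcal Y_n]\ge\kappa c\,c_2/2$.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\lim_{n\to\infty}\Pb[\mathcal Y_n]=0$.
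\end{lemma}

\begin{proof}
A touching point is at distance at least $n$ from one of the two ends. We treat the case of the right end; the other is identical.

Condition on $\Gamma$ and on the variables strictly above it. The only information this gives on the remaining triangles is that those of $\Gamma$ are $\frac12$-closed. If there is a touching point, reveal the leftmost path $\pi$ from the bottom to a touching point through $1$-open triangles below $\Gamma$. Let $z$ be its endpoint, and assume that $z$ is at distance at least $n$ from the right end.

The region below $\Gamma$ and to the right of $\pi$ is a quad $Q$. Its ends are $\{z\}$ and a part of the right end of $R$. Its side $I$ is the part of $\Gamma$ after $z$. Its side $I'$ consists of $\pi\setminus\{z\}$ and a part of the bottom. The exploration of $\pi$ has revealed no triangle of $I\cup T(Q)$.

The quad $Q$ is $n$-long. By Lemma~\ref{lem:cut}, it can be cut into $m:=\lfloor\log n/\log M_0\rfloor$ quads that are $M_0$-long. Lemma~\ref{lem:touch} applies to each of them conditionally on the others. So with conditional probability at least $1-(1-c_3)^m$, some $1$-open triangle of $I$ is joined to $I'$ through $1$-open triangles of $T(Q)$. This triangle is a touching point different from $z$. Accounting for both ends, we get $\Pb[\mathcal Y_n]\le2(1-c_3)^m$.
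\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} were both derived from (A2), and they contradict each other. By Theorem~\ref{thm:DGPS}, (A1) holds.
\end{proof}

\subsection{Consequence for the height function}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
The spin $\sigma:=(-1)^h$ has the law $\nu_U^+$ obtained by conditioning $\nu_D$, for a large $D$, to be $+$ off $U$. By monotonicity, $\nu_U^+$ decreases to a measure $\nu^+$ as $U\uparrow V$. As usual for a maximal measure, $\nu^+$ is tail trivial and dominates its image $\nu^-$ under a change of sign. By Theorem~\ref{thm:DGPS}, the interfaces of $\nu^+$ have law $\mathbf P_x$.

By Theorem~\ref{thm:main} and the Borel--Cantelli lemma, $\nu^+$-almost surely there is an infinite monochromatic cluster containing circuits around every ball. Its sign is deterministic by tail triviality. If it were $-$, then $\nu^-$ would have circuits of minuses around every ball by domination, and circuits of pluses by symmetry. Infinitely many loops would then surround $0$, which is impossible. So the sign is $+$, and under $\nu^+$ every circuit of minuses is surrounded by a loop.

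If $|h_0|\ge k+2$, then $0$ is surrounded by a circuit of minuses of diameter at least $k$. This event is decreasing, so its probability under $\nu^+_U$ is at most its probability under $\nu^+$. The latter is at most $\mathbf P_x[\mathsf R\ge k]\le e^{-ck}$.
\end{proof}

\end{document}
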